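# Endpoint Poincaré and Bourgain–Brezis inequalities on all nilpotent groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Poincaré inequalities for differential forms on every simply connected nilpotent Lie group, including the limiting cases of $L^1$ data and of bounded primitives. The exponents are read off from Lie algebra cohomology, and they are optimal whenever the two cohomology groups involved each have a single weight. On every homogeneous group, we show that an invariant constraint restores the $L^1$ Hardy–Littlewood–Sobolev inequality, with the optimal Lorentz target, if and only if it excludes Dirac masses. On Carnot groups, including $\mathbb R^n$, the same condition yields the strong Bourgain–Brezis inequality, and hence bounded solutions in critical Sobolev spaces. The endpoint results all follow from one elementary inequality for measures on a metric space.

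## 1. Introduction

### 1.1. Previous results

Let $G$ be a simply connected nilpotent Lie group with a left-invariant Riemannian metric. On a bounded geometry simplicial model of $G$, the space $\ell^{q,p}H^k(G)$ is the quotient of the $\ell^p$ cocycles of degree $k$ by those having an $\ell^q$ primitive. It is a quasi-isometry invariant, and its vanishing is the large-scale Poincaré inequality for $k$-forms.

For Carnot groups and $1<p,q<\infty$, Pansu and Rumin [PR] proved vanishing in a range determined by the weights of $H^*(\mathfrak g)$. Their singular integral method does not reach $p=1$ or $q=\infty$. Baldi, Franchi and Pansu treated $p=1$ on $\mathbb R^n$ and on Heisenberg groups [BFP1] (see also [PT]), and later $q=\infty$ on Heisenberg groups [BFP2]. Estimates on the Cartan group were obtained recently in [BR].

These endpoint results rest on Bourgain–Brezis inequalities, which come in two strengths.

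*Inequalities with $L^1$ data.* After [BB1, BB2, LS], Van Schaftingen [VS] characterized the admissible differential constraints on $\mathbb R^n$ as the cocanceling ones. The optimal Lorentz refinements are due to Hernandez and Spector [HeS] and to Stolyarov [S1]. Stolyarov treated all invariant constraints on $\mathbb R^n$, recently also for anisotropic dilations [S2]. On Carnot groups, sufficient conditions are known [CVS, VSY], and [VSY] asks whether they are necessary.

*Strong inequalities, with data in $L^1$ plus a negative Sobolev space.* By duality these produce solutions which are bounded and also lie in a critical Sobolev space. They were proved by a delicate nonlinear approximation scheme in [BB1, BB2]. This scheme was extended to a subclass of cocanceling operators in [VS], to first-order subelliptic spaces in [WY], and to fractional spaces in restricted degrees in [BRWY]. The Euclidean Hodge system was settled in the full critical Sobolev scale in 2026 [DDSWY]. See also Arsénio [A1, A2], who covers ranges of Besov and Triebel–Lizorkin spaces. The fractional problem on Heisenberg groups is raised in [BRWY, Open problem 1.4].

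### 1.2. Poincaré inequalities

Let $n=\dim G\ge2$. A *weighting* is a basis $X_1,\dots,X_n$ of $\mathfrak g$, with positive integers $w_i$, such that
$$[X_i,X_j]\in\operatorname{span}\{X_l:w_l\ge w_i+w_j\}.$$
The lower central series always provides one, which we call standard. Keeping only the terms with $w_l=w_i+w_j$ defines a graded Lie algebra $\mathfrak g_0$. Put $Q=\sum w_i$.

The spaces $H^k(\mathfrak g_0)$, $0\le k\le n$, are nonzero [Di] and graded by weight. Let $w_-(k)$ and $w_+(k)$ be their smallest and largest weights, and set
$$\alpha_k=w_+(k)-w_-(k-1),\qquad \alpha_k^-=w_-(k)-w_+(k-1).$$
We write $\|\cdot\|_{q,s}$ for Lorentz norms. Recall that $L^{q,1}\subset L^{q,q}=L^q$.

**Theorem 1.** *Fix any weighting of $G$. Let $1\le k\le n$ and $1\le p\le q\le\infty$.*

1. *If $\frac1p-\frac1q\ge\frac{\alpha_k}Q$, then $\ell^{q,p}H^k(G)=0$, except possibly when equality holds and $(p,k)=(1,n)$ or $(q,k)=(\infty,1)$.*
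2. *If $\frac1p-\frac1q<\frac{\alpha_k^-}Q$, then $\ell^{q,p}H^k(G)\ne0$.*
3. *If $k\le n-1$, every closed $k$-form $\omega\in L^1(G)$ has a primitive $\phi_0+\phi_1$, depending linearly on $\omega$, with*
$$\|\phi_0\|_1+\|\phi_1\|_{Q/(Q-\alpha_k),\,1}\le C\|\omega\|_1 .$$

The critical cases $p=1$ and $q=\infty$ are new for general Carnot groups. For general nilpotent groups, part 1 is new even for $1<p,q<\infty$. For graded groups, part 2 is due to [PR]. By the theorems of Gromov and Malcev, Theorem 1 applies to finitely generated groups of polynomial growth.

Suppose that $2\le k\le n-1$ and that $H^{k-1}(\mathfrak g_0)$ and $H^k(\mathfrak g_0)$ each have one weight. Then Theorem 1 determines exactly the pairs $(p,q)$ for which the cohomology vanishes. For the standard weighting the two exceptions in part 1 do occur, by $Q$-parabolicity (compare [BFP1, §1.2]).

When several weights occur, we do not decide the range between $\alpha_k^-$ and $\alpha_k$, but the free choice of weighting can narrow it. On the Engel group in degree 2, the weights $(1,2,3,4)$ give vanishing for $\frac1p-\frac1q\ge\frac25$. The bound of [PR, Theorem 1.1] is $\frac37$.

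### 1.3. Bourgain–Brezis inequalities

Now let $G$ be a homogeneous group with identity $0$, dilations $\delta_R$ ($R>0$) whose exponents are at least 1, and homogeneous dimension $Q$. Let $0<\alpha<Q$ and $q=Q/(Q-\alpha)$. A *kernel of type $\alpha$* is a function that is smooth off $0$ and homogeneous of degree $\alpha-Q$.

A *constraint* is a weak-$*$ closed subspace $W\subset\mathcal S'(G;\mathbb R^m)$ invariant under left translations and dilations. It is *Dirac-free* if it contains no point mass $e\delta_0$ with $e\in\mathbb R^m\setminus\{0\}$. On $\mathbb R^n$, the kernel of a homogeneous differential operator is Dirac-free exactly when the operator is cocanceling.

**Theorem 2.** *Let $W$ be a constraint and $K\ne0$ a scalar kernel of type $\alpha$. The following are equivalent.*

1. *$W$ is Dirac-free.*
2. *$\|u*K\|_{q,1}\le C\|u\|$ for all finite measures $u\in W$.*
3. *$\|u*K\|_q\le C\|u\|_1$ for all $u\in W\cap L^1$.*

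For abelian $G$ this is the theorem of [S1, S2].

For the strong inequality, let $1\le s<\infty$, let primes denote conjugate exponents, and let $(\mathcal X,\mathcal Y)$ be one of the following dual pairs.

- **(a)** $G$ is a Carnot group with sub-Laplacian $\mathcal L\ge0$, and $\mathcal X=\mathcal L^{\alpha/2}L^{q,s}$, $\mathcal Y=\mathcal L^{-\alpha/2}L^{q',s'}$.
- **(b)** $G=\mathbb R^n$, and $(\mathcal X,\mathcal Y)$ is $(\dot F^{-\alpha}_{q,s},\dot F^{\alpha}_{q',s'})$ or $(\dot B^{-\alpha}_{q,s},\dot B^{\alpha}_{q',s'})$.

Since $\alpha q'=Q$, the space $\mathcal Y$ is critical. Its elements are distributions modulo constants. We norm it by duality with $(\mathcal D_0,\|\cdot\|_{\mathcal X})$, where $\mathcal D_0$ is the space of test functions of mean zero.

**Theorem 3.**

1. *If $W$ is a Dirac-free constraint, then $\|f\|_{\mathcal X}\le C\|f\|_{L^1+\mathcal X}$ for all $f\in W\cap(L^1+\mathcal X)$.*
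2. *Let $T$ be a matrix of left-invariant differential operators, each row homogeneous of positive degree. Suppose that $\{\psi(0):\psi\in\mathcal S(G;\mathbb R^m),\ T\psi=0\}=\mathbb R^m$. Then for every $\varphi\in\mathcal Y$ there is $b\in L^\infty\cap\mathcal Y$ with*
$$Tb=T\varphi,\qquad \|b\|_\infty+\|b\|_{\mathcal Y}\le C\|\varphi\|_{\mathcal Y}.$$

Already on $\mathbb R^n$, this covers every cocanceling operator and the endpoint $s'=\infty$. For example, if $n\ge2$ and $f\in L^{n,\infty}$, then $\operatorname{div}b=f$ has a solution with both $b\in L^\infty$ and $\nabla b\in L^{n,\infty}$.

For Rumin's complex $(E_0^*,d_c)$ we obtain scale-invariant statements.

**Corollary 4.** *Let $G$ be a Carnot group and $1\le k\le n-1$.*

1. *Every $d_c$-closed $\omega\in L^1(G;E_0^k)$ of pure weight $w=w_+(k)$ has a primitive $\phi$ whose component of weight $v$ satisfies $\|\phi_v\|_{Q/(Q-w+v),\,1}\le C\|\omega\|_1$, for each $v$.*
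2. *If $H^k(\mathfrak g)$ has a single weight, then Theorem 3(2) applies to $T=d_c$ on $E_0^k$.*

On Heisenberg groups the weight hypotheses are automatic. There, part 1 improves the global inequality of [BFP1] from $L^q$ to $L^{q,1}$, and part 2 solves the Bourgain–Brezis selection problem in every degree and for every $0<\alpha<Q$.

### 1.4. Method

Being Dirac-free means that the constraint annihilates a matrix-valued bump $\Psi$ with $\Psi(0)=\mathrm{Id}$. The average of $N$ dyadic dilates of $\Psi$ is within $O(1/N)$ of a *nonnegative scalar* function. It therefore prevents measures of constant sign from concentrating. We reduce to such measures by cancelling nearby masses of opposite sign, one scale at a time.

Accounting for mass scale by scale goes back to [ASW, S1]. Correcting a test function at one point by a solution of the adjoint equation appears in [BVS]. Step 4 below adapts the good-$\lambda$ argument of [MW], and Section 4 adapts Rumin's retraction [R].

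## 2. An inequality for measures

Let $(X,\rho)$ be a separable metric space with a Borel measure. Let $J$ be $\mathbb Z$ or $\{j\in\mathbb Z:j\ge j_0\}$, and assume that open balls satisfy $|B(x,2^j)|\asymp2^{jQ}$ for $j\in J$. Fix $1<q<\infty$ and put
$$\beta=Q/q,\qquad\alpha=Q-\beta,\qquad\kappa_j(x,z)=(1+2^{-j}\rho(x,z))^{-Q-1}.$$
Let $\mathcal B_j(x)$ be the set of functions $\psi$ such that $|\psi(z)|\le\kappa_j(x,z)$ for all $z$, and
$$|\psi(z)-\psi(z')|\le2^{-j}\rho(z,z')\,\kappa_j(x,z)\quad\text{whenever }\rho(z,z')\le2^j .$$
We give $\mathbb R^m$ the $\ell^1$ norm. For a finite $\mathbb R^m$-valued measure $u$, with total variation $\|u\|$, set
$$u_j^*(x)=2^{-j\beta}\sup_{\psi\in\mathcal B_j(x)}\Big|\int\psi\,du\Big|.$$
We use the quasi-norm $\|f\|_{q,s}=\big\|t\,|\{|f|>t\}|^{1/q}\big\|_{L^s(dt/t)}$, which is equivalent to a norm.

**Theorem 5.** *For $x\in X$ and $j\in J$, let $\Psi_{x,j}$ be an $m\times m$ matrix function with entries in $C_0\mathcal B_j(x)$ and with $\Psi_{x,j}(x)=\mathrm{Id}$. Let $u$ be a finite $\mathbb R^m$-valued measure, and let $V_j$ be measurable functions with*
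$$2^{-j\beta}\Big|\int\Psi_{x,j}\,du\Big|\le V_j(x).$$
*Then, for $1\le r,s\le\infty$,*
$$\Big\|\sum_{j\in J}u_j^*\Big\|_{q,s}\le C\Big(\|u\|+\big\|\sup_jV_j\big\|_{q,s}\Big),\tag{1}$$
$$\big\|(\|u_j^*\|_{q,s})_j\big\|_{\ell^r}\le C\Big(\|u\|+\big\|(\|V_j\|_{q,s})_j\big\|_{\ell^r}\Big).\tag{2}$$
*The constant depends only on $m$, $C_0$, the exponents and the volume bounds.*

**Proof.** For a finite positive measure $\nu$, put $P_j\nu(x)=2^{-j\beta}\int\kappa_j(x,z)\,d\nu(z)$. We use three facts.

- **(P1)** If $\rho(x,y)\le5\cdot2^j$, then $P_j\nu(y)\asymp P_j\nu(x)$ and $|P_j\nu(y)-P_j\nu(x)|\lesssim2^{-j}\rho(x,y)P_j\nu(x)$.
- **(P2)** $\|P_j\nu\|_{q,s}\lesssim\|\nu\|$.
- **(P3)** If $l\le j$, then $P_l\nu\le2^{(j-l)\beta}P_j\nu$, and
$$2^{-jQ}\int_{B(x,5\cdot2^j)}P_l\nu\lesssim2^{-(j-l)\alpha}P_j\nu(x).$$

Fact (P1) follows from $\kappa_j(x,z)\le(1+2^{-j}\rho(x,y))^{Q+1}\kappa_j(y,z)$, which also shows that $u_j^*$ is continuous. Fact (P2) follows from $\int\kappa_j(x,z)\,dx\lesssim2^{jQ}$ and $\|f\|_{q,1}\lesssim\|f\|_1^{1/q}\|f\|_\infty^{1/q'}$. For (P3), use $\kappa_l\le\kappa_j$ and
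$$\int_{B(x,5\cdot2^j)}\kappa_l(y,z)\,dy\lesssim2^{lQ}\kappa_j(x,z).$$
If $\rho(x,z)\le10\cdot2^j$, this follows by integrating over all of $X$. Otherwise the integrand is $\lesssim2^{(l-j)(Q+1)}\kappa_j(x,z)$.

By monotone convergence it suffices to treat a finite interval of scales $[a,b]\subset J$, with constants independent of the interval.

**Step 1: cancelling opposite masses.** Let $v$ be a finite real measure, and let $(x_i)$ be dense in $X$. Run through the balls $B(x_i,2^{j+1})$ in order. In each ball, remove equal masses from what remains of $v^+$ and $v^-$, until one of them vanishes on that ball. In the limit,
$$v=v'+\sum_iv_i,\qquad|v|=|v'|+\sum_i|v_i|,$$
where $v_i$ has mean zero and is carried by $B(x_i,2^{j+1})$. The remainder $v'$ has constant sign on every ball of radius $2^j$.

Start from $u_{a-1}=u$. For $j=a,\dots,b$, apply this procedure to each component of $u_{j-1}$, and call the remainder $u_j$. Put $\mu_j=|u_j|$ and $\gamma_j=\mu_{j-1}-\mu_j\ge0$. Then $\sum_j\|\gamma_j\|\le\|u\|$. With $\sigma=\min(1,\alpha)$, define
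$$D_j=P_j\mu_j,\qquad\Gamma_j=\sum_{i=a}^j2^{-(j-i)\sigma}P_j\gamma_i,\qquad F=\sum_{j=a}^bD_j .$$
By (P2),
$$\|D_j\|_{q,s}\lesssim\|u\|,\qquad\sum_j\|\Gamma_j\|_{q,s}\lesssim\|u\|.\tag{3}$$
In particular $\|F\|_{q,s}<\infty$.

For $\psi\in\mathcal B_j(x)$ and $i\le j$ we have
$$\Big|\int\psi\,d(u_{i-1}-u_i)\Big|\le2^{i-j+1}\int\kappa_j(x,z)\,d\gamma_i(z).$$
For $i=j$ this is the size bound on $\psi$. For $i<j$, subtract from $\psi$ its value at the centre of the ball carrying each mean-zero piece. Summing over $i$ gives
$$2^{-j\beta}\Big|\int\psi\,d(u-u_j)\Big|\le2\Gamma_j(x),\qquad\text{hence}\qquad u_j^*\le D_j+2\Gamma_j.\tag{4}$$

**Step 2: non-concentration.** Let $N$ be a large integer, to be chosen later. Only constants written $C_N$ may depend on it. Fix $x$ and $j\in[a+N,b]$, put $l=j-N$, and set
$$\Phi=\frac1N\sum_{i=l+1}^j\Psi_{x,i},\qquad\theta=\frac1N\sum_{i=l+1}^j\mathbf 1_{B(x,2^i)}.$$
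Write $t=\rho(x,z)$. Since $\Psi_{x,i}(x)=\mathrm{Id}$,
$$|\Psi_{x,i}(z)-\mathbf 1_{B(x,2^i)}(z)\,\mathrm{Id}|\lesssim\min\{2^{-i}t,(2^{-i}t)^{-Q-1}\}.$$
Summing two geometric series, we get
$$|\Phi-\theta\,\mathrm{Id}|\le CN^{-1}\kappa_j(x,\cdot).\tag{5}$$

We also have
$$\kappa_l(x,\cdot)\le\theta+CN^{-1}\kappa_j(x,\cdot).\tag{6}$$
Indeed, $\theta=1$ if $t<2^{l+1}$. If $2^{l+h}\le t<2^{l+h+1}$ with $1\le h<N$, then $\theta=1-h/N\ge1/(h+1)\ge2^{-h}\ge\kappa_l$. If $t\ge2^j$, then $\kappa_l\lesssim2^{-N}\kappa_j$.

Each component of $u_j$ has constant sign on $B(x,2^j)$, so $\int\theta\,d\mu_j=|\int\theta\,du_j|$. By (5) and (6),
$$\int\kappa_l(x,\cdot)\,d\mu_j\le\Big|\int\Phi\,du_j\Big|+\frac{C_1}N\int\kappa_j(x,\cdot)\,d\mu_j .$$
The entries of $\Phi$ lie in $C_N\mathcal B_j(x)$. Thus (4) and the hypothesis give
$$P_l\mu_j\le LD_j+C_N\Big(\Gamma_j+\max_{l<i\le j}V_i\Big),\qquad L=C_12^{N\beta}/N .$$
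Moreover $D_l=P_l\mu_j+\sum_{l<i\le j}P_l\gamma_i\le P_l\mu_j+C_N\Gamma_j$. Therefore
$$D_{j-N}\le A_j+C_N\Big(\Gamma_j+\max_{j-N<i\le j}V_i\Big),\qquad A_j:=\min\{P_{j-N}\mu_j,\ LD_j\}.\tag{7}$$

**Step 3: the terms $A_j$ are small.** We claim that
$$\big\|\sup_jA_j\big\|_{q,s}\le CN^{-1/q'}\|F\|_{q,s},\qquad\|A_j\|_{q,s}\le CN^{-1/q'}\|D_j\|_{q,s}.\tag{8}$$
By (P1) there is $c>0$ such that $D_j(x)>t$ implies $D_j>ct$ on $B(x,2^j)$. Fubini's theorem and (P3) give
$$\int_{\{D_j>t\}}P_{j-N}\mu_j\lesssim\int_{\{D_j>ct\}}\Big(2^{-jQ}\int_{B(y,2^j)}P_{j-N}\mu_j\Big)dy\lesssim2^{-N\alpha}\int_{\{D_j>ct\}}D_j .$$
By Chebyshev's inequality,
$$|\{A_j>Lt\}|\lesssim\frac{2^{-N\alpha}}{Lt}\int_{\{D_j>ct\}}D_j .$$
Summing over $j$,
$$|\{\sup_jA_j>Lt\}|\lesssim\frac{2^{-N\alpha}}{Lt}\int_{\{F>ct\}}F\lesssim\frac{2^{-N\alpha}}L\sum_{i\ge0}2^i|\{F>2^ict\}| .$$
Take $q$-th roots, multiply by $Lt$, and take the $L^s(dt/t)$ norm. This yields
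$$\big\|\sup_jA_j\big\|_{q,s}\lesssim L^{1/q'}2^{-N\alpha/q}\sum_{i\ge0}2^{-i/q'}\,\|F\|_{q,s}.$$
Since $\beta/q'=\alpha/q$, we have $L^{1/q'}2^{-N\alpha/q}=(C_1/N)^{1/q'}$. This proves the first inequality in (8). The same computation for a single $j$ proves the second.

**Step 4: the sum is controlled by the supremum.** We claim that
$$\|F\|_{q,s}\lesssim\big\|\sup_jD_j\big\|_{q,s}+\|u\|.\tag{9}$$
Put $H=\sup_j(D_j+\Gamma_j)$ and $F_j=\sum_{i\ge j}D_i$. By (P1),
$$|F_j(y)-F_j(x)|\lesssim H(x)\qquad\text{for }y\in B(x,5\cdot2^j).\tag{10}$$
By (P3) and the identity $\mu_l=\mu_j+\sum_{l<i\le j}\gamma_i$,
$$2^{-jQ}\int_{B(x,5\cdot2^j)}(F-F_j)\lesssim\sum_{a\le l<j}2^{-(j-l)\alpha}P_j\mu_l(x)\lesssim H(x).\tag{11}$$

Let $Z=\{F>2t,\ H\le\varepsilon t\}$, with $\varepsilon$ small. For $x\in Z$, let $j=j(x)$ be the largest index with $F_j(x)>5t/4$. Then $F_j(x)\le(5/4+\varepsilon)t$. By (10), $t<F_j<3t/2$ on $B(x,5\cdot2^j)$. So this ball lies in $\{F>t\}$, and $F-F_j>t/2$ on its intersection with $Z$. By (11),
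$$|Z\cap B(x,5\cdot2^j)|\le C\varepsilon|B(x,2^j)| .$$
The $5r$-covering lemma now gives $|Z|\le C\varepsilon|\{F>t\}|$. Hence
$$|\{F>2t\}|\le C\varepsilon|\{F>t\}|+|\{H>\varepsilon t\}| .$$
Since $\|F\|_{q,s}<\infty$, a small fixed $\varepsilon$ gives $\|F\|_{q,s}\lesssim\|H\|_{q,s}$. With (3), this proves (9).

**Step 5: absorption.** Use (7) for $D_a,\dots,D_{b-N}$, and (3) for the remaining terms, of which there are at most $N$. By (8) and (9),
$$\|F\|_{q,s}\le CN^{-1/q'}\|F\|_{q,s}+C_N\Big(\|u\|+\big\|\sup_jV_j\big\|_{q,s}\Big).$$
Choose $N$ so that the first term can be absorbed. Then (1) follows from (3) and (4).

Similarly, (7) and (8) give, for large $N$,
$$\|D_{j-N}\|_{q,s}\le\tfrac12\|D_j\|_{q,s}+C_N\Big(\|\Gamma_j\|_{q,s}+\sum_{j-N<i\le j}\|V_i\|_{q,s}\Big).$$
Taking $\ell^r$ norms and using (3) and (4) proves (2). ∎

## 3. Proofs of Theorems 2 and 3

A homogeneous group carries a symmetric subadditive homogeneous norm $|\cdot|$ [HS]. We apply Section 2 with $\rho(x,z)=|x^{-1}z|$ and $J=\mathbb Z$. For a Schwartz function $\psi$, the function
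$$\psi_{x,j}(z)=\psi(\delta_{2^{-j}}(x^{-1}z))$$
lies in $C\mathcal B_j(x)$. Here we use that, in exponential coordinates, the Euclidean norm of $h$ is $\lesssim|h|$ for $|h|\le1$.

A constraint $W$ is the annihilator of $W^\perp\subset\mathcal S$. So $W$ is Dirac-free if and only if the values at $0$ of the elements of $W^\perp$ fill $\mathbb R^m$. In that case there is a matrix $\Psi$ with rows in $W^\perp$ and $\Psi(0)=\mathrm{Id}$. By invariance,
$$\langle f,\Psi_{x,j}\rangle=0\qquad\text{for all }f\in W,\ x\in G,\ j\in\mathbb Z.\tag{12}$$

If $K$ has type $\alpha$, a dyadic partition of unity gives $K(z^{-1}x)=\sum_j2^{-j\beta}\psi_{x,j}(z)$ for $z\ne x$, with one fixed $\psi\in C_c^\infty$. Therefore
$$|u*K|\lesssim\sum_ju_j^*\quad\text{almost everywhere.}\tag{13}$$

**Proof of Theorem 2.** If $W$ is Dirac-free, apply inequality (1) with $s=1$ and $V_j=0$, and use (13). This gives statement 2, which implies statement 3.

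Suppose that $e\delta_0\in W$ with $e\neq0$. By translation invariance, $e\cdot\psi\equiv0$ for all $\psi\in W^\perp$. So $fe\in W$ for every scalar $f\in L^1$. Statement 3, applied to an approximate identity, would give $K\in L^q$ by Fatou's lemma. This is impossible, because $|K|^q$ is homogeneous of degree $-Q$. ∎

**Proof of Theorem 3.** Let $\Psi$ be a Schwartz matrix with $\Psi(0)=\mathrm{Id}$. We claim that if $u\in L^1$, $v\in\mathcal X$, and $u+v$ annihilates every $\Psi_{x,j}$, then
$$\|u\|_{\mathcal X}\lesssim\|u\|_1+\|v\|_{\mathcal X}.\tag{14}$$
We apply Theorem 5 with $V_j(x)=2^{-j\beta}|\langle v,\Psi_{x,j}\rangle|$. Let $\mathcal M$ be the Hardy–Littlewood maximal operator.

In case (a) we use two standard facts [F]. The operator $\mathcal L^{-\alpha/2}$ is convolution with a kernel of type $\alpha$. Its inverse $\mathcal L^{\alpha/2}$ is convolution with a distribution that is homogeneous of degree $-Q-\alpha$ and smooth off $0$.

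The first fact and (13) give $\|u\|_{\mathcal X}\lesssim\|\sum u_j^*\|_{q,s}$. The second gives $|\mathcal L^{\alpha/2}\Psi(z)|\lesssim(1+|z|)^{-Q-\alpha}$. Writing $v=\mathcal L^{\alpha/2}g$, we obtain
$$V_j(x)\lesssim2^{-jQ}\int(1+2^{-j}\rho(x,z))^{-Q-\alpha}|g(z)|\,dz\lesssim\mathcal Mg(x).$$
Since $\mathcal M$ is bounded on $L^{q,s}$, inequality (1) gives (14).

In case (b), let $\Delta_i$ be the Littlewood–Paley projection at length scale $2^i$. Then $2^{i\alpha}|\Delta_iu|\lesssim u_i^*$. Also $v=\sum_i\Delta_iv$ in $\mathcal S'$, and
$$V_j\lesssim\sum_i2^{-\alpha|i-j|}\mathcal M(2^{i\alpha}\Delta_iv).$$
The terms $i\ge j$ use only the size of $\Psi_{x,j}$. For $i<j$, write $\Delta_i=\tilde\Delta_i\Delta_i$ with a slightly wider projection, and use $|\tilde\Delta_i\Psi_{x,j}|\lesssim2^{-2\alpha(j-i)}\kappa_j(x,\cdot)$.

In particular, $\sup_jV_j\lesssim\mathcal M(\sup_i2^{i\alpha}|\Delta_iv|)$, so (1) gives (14) for Triebel–Lizorkin spaces. For Besov spaces, use (2) and Young's inequality on $\mathbb Z$. This proves the claim.

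Part 1 follows from (12) and (14).

For part 2, choose $\Psi$ with rows in $\ker T$ and $\Psi(0)=\mathrm{Id}$. Let $T^t$ be the formal transpose. Then $T^tC_c^\infty\subset\mathcal D_0$, and this subspace annihilates every $\Psi_{x,j}$. By (14),
$$|\langle\varphi,u\rangle|\le C\|\varphi\|_{\mathcal Y}\big(\|u\|_1+\operatorname{dist}_{\mathcal X}(u,T^tC_c^\infty)\big),\qquad u\in\mathcal D_0 .$$
By the Hahn–Banach theorem, $\langle\varphi,u\rangle=\int b\cdot u+\eta(u)$ on $\mathcal D_0$, where
$$\|b\|_\infty\le C\|\varphi\|_{\mathcal Y},\qquad|\eta(u)|\le C\|\varphi\|_{\mathcal Y}\operatorname{dist}_{\mathcal X}(u,T^tC_c^\infty).$$
Since $\eta$ vanishes on $T^tC_c^\infty$, we have $Tb=T\varphi$. Since the distance is at most $\|u\|_{\mathcal X}$, we have $\|b\|_{\mathcal Y}\le(C+1)\|\varphi\|_{\mathcal Y}$. ∎

**Example: the question of [VSY].** On the first Heisenberg group, let $X,Y$ be the horizontal fields, $Z=[X,Y]$, and $Af=(\mathcal Lf,Zf)$. The range of $A$ lies in the constraint $\{Zu_1=\mathcal Lu_2\}$. This constraint is Dirac-free, because $Z\delta_0$ and $\mathcal L\delta_0$ are linearly independent. The functions $Xf$ and $Yf$ are convolutions of $\mathcal Lf$ with kernels of type 1, so Theorem 2 gives
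$$\|Xf\|_{4/3,1}+\|Yf\|_{4/3,1}\lesssim\|\mathcal Lf\|_1+\|Zf\|_1,\qquad f\in C_c^\infty .$$

The criterion of [VSY] requires an operator $B$ with $BA=0$ whose symmetrized symbols have no common kernel. These symbols are obtained from the algebra homomorphism $X\mapsto\xi_1$, $Y\mapsto\xi_2$, $Z\mapsto0$. The symbol of $A$ is $(-|\xi|^2,0)$, so the symbols of any such $B$ all kill $(1,0)$. The criterion is therefore not necessary.

## 4. Homotopies on a nilpotent group

Fix a weighting and use exponential coordinates, in which Lebesgue measure is bi-invariant. Let $\delta_RX_i=R^{w_i}X_i$. This map need not be an automorphism. However, the rescaled law
$$x\cdot_Ry=\delta_R^{-1}(\delta_Rx\cdot\delta_Ry)$$
is polynomial in $x$, $y$ and $1/R$. As $R\to\infty$, it tends to the law of the group $G_0$ with Lie algebra $\mathfrak g_0$.

### 4.1. Bumps and distance

Say that a family of functions $(f_R)_{R\ge1}$ belongs to $\mathcal O(c)$ if the functions $R^{-c}f_R\circ\delta_R$ form a bounded set in $C_c^\infty$.

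The left- and right-invariant fields generated by $X_i$ map $\mathcal O(c)$ to $\mathcal O(c-w_i)$. Indeed, after rescaling and multiplication by $R^{w_i}$, they become the corresponding fields for $\cdot_R$. Multiplication by a polynomial of weighted degree at most $c'$ maps $\mathcal O(c)$ to $\mathcal O(c+c')$.

**Lemma 6.** *There is a left-invariant distance on $G$, inducing its topology, with $|B(x,R)|\asymp R^Q$ for $R\ge1$ and with the following property. If $f\in\mathcal O(0)$ and $1\le2^j\le R\le2^{j+1}$, then $z\mapsto f_R(x^{-1}z)$ lies in $C\mathcal B_j(x)$.*

**Proof.** Let $\tilde G$ be the free nilpotent group of the same step as $G$, on generators $\tilde X_i$ of weight $w_i$. It has automorphic dilations $\tilde\delta_R$ and a norm as in [HS]. Let $\mathrm{pr}:\tilde G\to G$ be the projection. Put $|x|=\min\{|\tilde x|:\mathrm{pr}\,\tilde x=x\}$ and $\rho(x,z)=|x^{-1}z|$.

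By the definition of a weighting, the linear maps $\delta_R^{-1}\circ\mathrm{pr}\circ\tilde\delta_R$ are uniformly bounded for $R\ge1$. They have the common right inverse $X_i\mapsto\tilde X_i$. Hence $\delta_R^{-1}B(0,R)$ lies between two fixed Euclidean balls. This gives the volume bound, and shows that $f_R$ is supported in $B(0,CR)$.

The uniform bound also shows that $\delta_R^{-1}h$ has Euclidean norm $\lesssim|h|/R$ when $|h|\le R$. The laws $\cdot_R$ are uniformly smooth, so $|f_R(gh)-f_R(g)|\lesssim|h|/R$. ∎

### 4.2. An approximate Rumin retraction

Let $(\theta^i)$ be the coframe dual to $(X_i)$, and give $\theta^i$ the weight $w_i$. The weight of a left-invariant form is the largest weight of a monomial occurring in it. Its *leading part* is its component of that weight.

The differential $\partial$ on invariant forms does not increase weight. Its weight-preserving part is the differential $\partial_0$ of $\mathfrak g_0$.

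A finite-dimensional filtered complex over a field is a filtered direct sum of one-dimensional complexes and acyclic two-dimensional complexes [Ba]. So the invariant forms have a basis $(e_a)$, with weights $w(a)$, such that:

- the leading parts $\bar e_a$ also form a basis;
- each $\partial e_a$ is zero or a basis vector, and the nonzero ones are distinct.

Call a pair $(e_a,\partial e_a)$ of basis vectors *trivial* if its members have equal weight. Call a basis vector *essential* if it belongs to no trivial pair. The leading parts of the essential vectors represent a basis of $H^*(\mathfrak g_0)$.

Define $h(\partial e_a)=e_a$ for each trivial pair, and $h=0$ on all other basis vectors. Then $\pi=1-\partial h-h\partial$ is the coordinate projection onto the essential vectors. In degree $k$, let $\pi_+$ be the coordinate projection onto the essential vectors of weight $w_+(k)$.

We write forms as $\omega=\sum\omega_ae_a$, and pair them with *test vectors* $\psi=(\psi_a)$ by $\langle\omega,\psi\rangle=\sum\int\omega_a\psi_a$. Transposes refer to this pairing. We denote the $a$-th constant coordinate vector by $e_a^*$.

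We have $d=\partial+D$, where $D(fe_a)=\sum_iX_if\,\theta^i\wedge e_a$. Put
$$\Theta=1-dh-hd=\pi+E,\qquad E=-Dh-hD,\qquad\Pi=\Theta^M,\qquad M=2Q+1.$$
The entries of $E$ are linear combinations of the $X_i$. The operator $\Pi$ commutes with $d$, and $1-\Pi=dB+Bd$ with $B=h\sum_{i<M}\Theta^i$. Expanding from either side,
$$\Pi=\sum_{i<M}E^i\pi\,\Theta^{M-1-i}+E^M=\sum_{i<M}\Theta^{M-1-i}\pi E^i+E^M.\tag{15}$$

Call a left-invariant differential operator *filtered* if its $(a,b)$ entry is a combination of monomials in the $X_i$ of total weight at least $w(a)-w(b)$. These operators form an algebra containing $d$, $h$, $\pi$ and $E$. Rescale forms and test vectors by
$$\hat\omega_a=R^{w(a)}\omega_a\circ\delta_R,\qquad\hat\psi_a=R^{-w(a)}\psi_a\circ\delta_R .$$
Then $\langle\omega,\psi\rangle=R^Q\langle\hat\omega,\hat\psi\rangle$.

After rescaling, a filtered operator $A$ has coefficients polynomial in $x$ and $1/R$. We write $\bar A$ for its limit as $R\to\infty$. The operator $\bar d$ is the exterior derivative of $G_0$ in the frame $(\bar e_a)$. Since derivatives kill constants, every essential $e_a$ satisfies
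$$\bar d\,\bar e_a=0,\qquad\bar\Pi\,\bar e_a=\bar e_a,\qquad\bar d^{\,t}e_a^*=0,\qquad\bar\Pi^te_a^*=e_a^*.\tag{16}$$

We also consider families of operators $T_R\omega(x)=\int T_R(g)\,\omega(xg)\,dg$. Such a family has *order $c$* if all its kernel entries are in $\mathcal O(c-Q)$. It is *filtered* if its $(a,b)$ entry is in $\mathcal O(w(b)-w(a)-Q)$.

Composing with $X_i$ on either side differentiates the kernel along a left- or right-invariant field. Hence composition with filtered differential operators preserves filtered families, and composition with $E$ lowers the order by one. By Young's inequality, a family of order $c$ satisfies
$$\|T_R\omega\|_q\lesssim R^{\,c-Q(1/p-1/q)}\|\omega\|_p,\qquad1\le p\le q\le\infty.\tag{17}$$

**Lemma 7.**

1. *Let $\omega$ be a family of $k$-forms with $\hat\omega$ bounded in $C_c^\infty$. Then $\Pi\omega\in\mathcal O(-w_-(k))$.*
2. *Let $\psi$ be a family of test vectors of degree $k$ with $\hat\psi$ bounded in $C_c^\infty$. Then $\Pi^t\psi\in\mathcal O(w_+(k))$ and $(1-\pi_+)\Pi^t\psi\in\mathcal O(w_+(k)-1)$.*
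3. *Let $T_R$ be filtered, from degree $k$ to degree $k'$, and put $c=w_+(k)-w_-(k')$. Then $\Pi T_R\Pi=T_R'\pi_++T_R''$, where $T'_R$ has order $c$ and $T''_R$ has order $c-1$.*

**Proof.** All weights lie in $[0,Q]$, and each factor $E$ gains one power of $R$. So, when we insert (15), the terms containing $E^M$ satisfy all the stated bounds.

For part 1, the first expansion leaves the terms $E^i\pi\Theta^{M-1-i}\omega$. The $a$-component of $\Theta^{M-1-i}\omega$ is in $\mathcal O(-w(a))$, and $\pi$ keeps only components with $w(a)\ge w_-(k)$.

For part 2, the transpose of the second expansion leaves the terms $(E^t)^i\pi(\Theta^t)^{M-1-i}\psi$. These lie in $\mathcal O(w_+(k)-i)$. For $i=0$, the components outside the range of $\pi_+$ lie in $\mathcal O(w_+(k)-1)$.

For part 3, use the first expansion on the left and the second on the right. This leaves terms $E^i\pi\tilde T_R\pi E^{i'}$ with $\tilde T_R$ filtered, and these have order $c-i-i'$. Finally, $\pi\tilde T_R(\pi-\pi_+)$ has order $c-1$. ∎

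Put $\epsilon_k=w_+(k)-w_-(k)$. We record the following known facts, with a proof.

**Lemma 8.** *The functions $w_\pm(k)$ are strictly increasing in $k$. For $1\le k\le n$,*
$$\epsilon_{n-k}=\epsilon_k<\alpha_k=\alpha_{n-k+1}<Q .$$

**Proof.** Work on $G_0$. Let $e=\bar e_a$ be essential, of degree $k$ and weight $w=w_-(k)$. By Cartan's formula, $e=\bar d\phi$, where $\phi$ is $1/w$ times the contraction of $e$ with the generator of the dilations. The $b$-component of $\phi$ is a homogeneous polynomial of degree $w-w(b)$, and the same holds for each $\bar\Theta^i\phi$. In particular $\bar E^M\phi=0$.

Suppose that $w_-(k-1)\ge w$. Then every $\pi\bar\Theta^i\phi$ has constant coefficients, so $\bar\Pi\phi$ is an invariant form by (15). But $\bar d\,\bar\Pi\phi=e$ by (16), and $e$ is nonzero in $H^k(\mathfrak g_0)$. This contradiction proves $w_-(k-1)<w_-(k)$, that is, $\epsilon_k<\alpha_k$.

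Poincaré duality for $\mathfrak g_0$ gives $w_\pm(n-k)=Q-w_\mp(k)$. This yields the two equalities and the monotonicity of $w_+$. Finally $\alpha_k<Q$, because $w_+(k)<Q$ if $k<n$, and $w_-(k-1)>0$ if $k>1$. ∎

### 4.3. The homotopy formula

Fix $\chi\in C_c^\infty(G)$ with $\int\chi=1$. Let $r_g$ denote right translation, so that $(r_g^*\omega)(x)=\mathrm{Ad}(g^{-1})^*\omega(xg)$. The generator of the maps $\delta_R$, read at $g$ in the left-invariant frame, is
$$Z(g)=\frac{1-e^{-\operatorname{ad}g}}{\operatorname{ad}g}\sum_iw_ig_iX_i\in\mathfrak g .$$
For fixed $g$ we regard $Z(g)$ as a left-invariant field. For $R>0$ put
$$S_R=\int\chi(g)\,r^*_{\delta_Rg}\,dg,\qquad H_R=\int\chi(g)\,r^*_{\delta_Rg}\,\iota_{Z(\delta_Rg)}\,dg .$$
Cartan's formula gives
$$R\,\partial_RS_R=dH_R+H_Rd.\tag{18}$$

Both $\iota_{X_i}$ and $\operatorname{ad}(X_i)^*$ lower weight by at least $w_i$. The $X_i$-coefficient of $Z(g)$ has weighted degree at most $w_i$. Hence the $(a,b)$ entries of $\mathrm{Ad}(g^{-1})^*$ and of $\mathrm{Ad}(g^{-1})^*\iota_{Z(g)}$ are polynomials of weighted degree at most $w(b)-w(a)$. So $S_R$ and $H_R$ are filtered families for $R\ge1$. By Lemma 7, on $k$-forms,
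$$\Sigma_R:=\Pi S_R\Pi\ \text{ has order }\epsilon_k,\qquad K_R:=\Pi H_R\Pi\ \text{ has order }\alpha_k.\tag{19}$$

Since $Z(\delta_Rg)=O(R)$ as $R\to0$, the operator $H^0=\int_0^1H_R\,dR/R$ is convolution with a finite compactly supported matrix measure. It satisfies $S_1-1=dH^0+H^0d$.

Put $A=-H^0+BS_1+\Pi S_1B$. This is again convolution with such a measure, so it is bounded on every $L^p$. It satisfies $1-\Sigma_1=dA+Ad$. Integrating (18), we obtain for $\tau\ge1$, on distributions,
$$1=\Sigma_\tau+dA_\tau+A_\tau d,\qquad A_\tau=A-\int_1^\tau K_R\,\frac{dR}R.\tag{20}$$

## 5. Proof of Theorem 1

**Proposition 9.** *Let $1\le k\le n-1$ and $q=Q/(Q-\alpha_k)$. Every closed $k$-form $\omega\in L^1$ satisfies*
$$\Big\|\int_1^\infty|K_R\omega|\,\frac{dR}R\Big\|_{q,1}\lesssim\|\omega\|_1 .$$

**Proof.** We use Section 2 with the distance of Lemma 6, with $\beta=Q-\alpha_k$, and with $u=\pi_+\omega$. By Lemmas 6 and 7(3),
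$$|K_R\omega|\lesssim u_j^*+2^{-j}P_j|\omega|\qquad\text{for }1\le2^j\le R\le2^{j+1}.$$
Also $u_j^*\lesssim P_j|\omega|$. By (P2), it suffices to bound $\sum_{j\ge j_0}u_j^*$ for some fixed $j_0$.

Let $e_a$ be essential, of degree $k$ and weight $w_+(k)$. The wedge product identifies test vectors of degree $k$ with $(n-k)$-forms, and $\bar d^{\,t}$ with $\pm\bar d$. Since $n-k\ge1$, (16) and the Poincaré lemma give a fixed $\hat\zeta\in C_c^\infty$ with $\bar d^{\,t}\hat\zeta=e_a^*$ near $0$. Let $\zeta_R$ be the family whose rescaling is $\hat\zeta$, and put
$$\psi_R^a=R^{-w_+(k)}\,\Pi^td^t\zeta_R .$$
By Lemma 7(2) and (16),
$$\psi^a\in\mathcal O(0),\qquad(1-\pi_+)\psi^a\in\mathcal O(-1),\qquad\pi_+\psi_R^a(0)=e_a^*+O(1/R).$$
Since $\Pi^td^t=d^t\Pi^t$ and $\omega$ is closed, $\int\psi_R^a(x^{-1}z)\cdot\omega(z)\,dz=0$ for every $x$.

Let $\Psi_R$ be the square matrix with rows $\pi_+\psi_R^a$. For $j\ge j_0$, with $j_0$ large, set
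$$\Psi_{x,j}(z)=\Psi_{2^j}(0)^{-1}\,\Psi_{2^j}(x^{-1}z).$$
These matrices satisfy the hypotheses of Theorem 5. Moving the components $(1-\pi_+)\psi^a_R$ to the other side of the orthogonality relation gives
$$2^{-j\beta}\Big|\int\Psi_{x,j}\,u\Big|\lesssim2^{-j}P_j|\omega|(x).$$
By (P2), the supremum over $j$ of the right side has $L^{q,1}$ norm $\lesssim\|\omega\|_1$. Inequality (1) completes the proof. ∎

**Proof of part 3.** By (17), (19) and Lemma 8, $\Sigma_\tau\omega\to0$ uniformly as $\tau\to\infty$. By (20) and Proposition 9, we may take $\phi_0=A\omega$ and $\phi_1=-\int_1^\infty K_R\omega\,dR/R$.

**Passage to cohomology.** We use [PR, Theorem 3.3], which holds on manifolds of bounded geometry for all $1\le p\le q\le\infty$. For all large $m,m'$, it identifies $\ell^{q,p}H^k$ with the smooth closed $k$-forms in $W^{m,p}$, modulo those having a smooth primitive in $W^{m',q}$.

Take $m>m'+n$. Suppose that a smooth closed $\omega\in W^{m,p}$ has a primitive $\phi\in L^p+L^q$. Then $S_1\phi-H^0\omega$ is a smooth primitive, and it lies in $W^{m',q}$ by Young's inequality and the Sobolev embedding. So for part 1 it suffices to find a primitive in $L^p+L^q$ for each closed $\omega\in L^p\cap L^\infty$.

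**Proof of part 1.** We have $Q/p\ge\alpha_k>\epsilon_k$, so $\Sigma_\tau\omega\to0$ uniformly. By (20), it is enough to show that $\int_1^\infty|K_R\omega|\,dR/R\in L^q$. This holds in three cases.

- If $\frac1p-\frac1q>\frac{\alpha_k}Q$, it follows from (17).
- Suppose that equality holds and $1<p<q<\infty$. The integrated kernel is $O((1+|g|)^{\alpha_k-Q})$, so it lies in $L^{Q/(Q-\alpha_k),\infty}$. The weak-type Young inequality applies.
- If equality holds, $p=1$ and $k<n$, use Proposition 9.

The remaining case is $q=\infty$, $p=Q/\alpha_k$, $k\ge2$, and we argue by duality. Apply (20) to a test form $\eta$ of degree $n-k$, and pair with $\omega$.

The term $dA_\tau\eta$ contributes nothing, because $\omega$ is closed. Next, $\|\Sigma_\tau\eta\|_{p'}\lesssim\tau^{\epsilon_k-\alpha_k}\|\eta\|_1\to0$. Finally, $d\eta$ is closed of degree $n-k+1\le n-1$, and $\alpha_{n-k+1}=\alpha_k$. So Proposition 9 applies to $d\eta$ with exponent $p'$. We obtain
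$$\Big|\int\omega\wedge\eta\Big|\lesssim(\|\omega\|_\infty+\|\omega\|_p)\,\|d\eta\|_1 .$$
By the Hahn–Banach theorem, $\omega$ has a primitive in $L^\infty$.

**Proof of part 2.** Suppose that $\ell^{q,p}H^k(G)=0$. Then every closed $k$-form in the Fréchet space $\bigcap_mW^{m,p}$ has a primitive in $L^q$. By the closed graph theorem, applied to the map into $L^q$ modulo closed forms, there is $m$ such that the primitive can be chosen with $\|\phi\|_q\lesssim\|\omega\|_{W^{m,p}}$.

Let $e_a$ be essential of degree $k$. Choose $\hat\xi\in C_c^\infty$ with $\bar d\hat\xi=\bar e_a$ on a neighbourhood of $0$. Choose $\hat\eta=fe_a^*$, where $f$ is a test function supported in that neighbourhood with $\int f=1$. Let $\xi_R$ and $\eta_R$ be the families with these rescalings, and put $\omega_R=\Pi d\xi_R$.

The form $\omega_R$ is closed. By Lemma 7 and (16),
$$\omega_R\in\mathcal O(-w_-(k)),\qquad d^t\Pi^t\eta_R\in\mathcal O(w_+(k-1)),\qquad\langle\omega_R,\Pi^t\eta_R\rangle=R^Q(1+o(1)).$$
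Write $\omega_R=d\phi_R$ with the bound above. Hölder's inequality gives, for large $R$,
$$R^Q\lesssim\|\phi_R\|_q\,\|d^t\Pi^t\eta_R\|_{q'}\lesssim R^{Q/p-w_-(k)}\,R^{Q/q'+w_+(k-1)}.$$
Hence $\frac1p-\frac1q\ge\alpha_k^-/Q$. ∎

## 6. Proof of Corollary 4

We use Rumin's theorem ([R]; see [PR, §4]). There are left-invariant differential operators
$$U=\Pi_E:E_0^*\to\Omega^*,\qquad V=\Pi_{E_0}\Pi_E:\Omega^*\to E_0^*$$
which intertwine $d_c$ and $d$, commute with dilations, and satisfy $VU=1$. The entry of $d_c$ from weight $v$ to weight $v'$ is homogeneous of degree $v'-v$, and it vanishes unless $v'>v$.

In particular, $d_c$ and $d_c^t$ kill constants. Transporting the Poincaré lemma by $U$, $V$ and their transposes, we obtain the following for $1\le k\le n-1$. Near $0$, every constant section of $E_0^k$ equals $d_c\xi$, and every constant test vector of degree $k$ equals $d_c^t\zeta$, with $\xi,\zeta\in C_c^\infty$.

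If $E_0^k$ has a single weight, each row of $d_c$ is homogeneous of positive degree. The compactly supported solutions $d_c\xi$ take every value at $0$. This proves part 2.

For part 1, let $W$ be the space of $d_c$-closed tempered Rumin $k$-forms of pure weight $w$. It is a constraint. Testing against $d_c^t\zeta$ shows that it is Dirac-free.

The dilations are now automorphisms. So the entries of $VS_RU$ and $VH_RU$ from weight $w$ to weight $v$ have kernels of the form $R^{w-v-Q}f(\delta_R^{-1}g)$, with $f\in C_c^\infty$, for all $R>0$. For $\omega\in W\cap L^1$, it follows that $VS_RU\omega\to0$ uniformly as $R\to\infty$. As $R\to0$, it tends to $\omega$ in distributions.

By Lemma 8, every weight $v$ of $E_0^{k-1}$ satisfies $0<w-v<Q$. Hence
$$\phi=-\int_0^\infty VH_RU\omega\,\frac{dR}R$$
converges in $L^1_{\mathrm{loc}}$, and $\phi_v$ is the convolution of $\omega$ with a matrix of kernels of type $w-v$. By (18), $d_c\phi=\omega$. Theorem 2 gives the estimate. ∎
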